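# Where to place a convex obstacle in a convex planar membrane

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex obstacle is translated inside a bounded convex planar domain. We prove that the first Dirichlet eigenvalue of the remaining region has exactly one local maximum as a function of the position, and no other interior critical point. Every local minimum is an extreme point of the set of admissible positions, so the obstacle then touches the boundary. No symmetry, smoothness or smallness is assumed. This settles the placement problem of Harrell–Kröger–Kurata and Henrot for convex planar domains. We also prove that a point interaction in such a domain has a unique optimal position for every coupling constant. Finally, we show that in a nonconvex domain the minimizing disc need not touch the boundary.

## 1. Introduction

Let $\Omega$ be a bounded domain and $K$ a compact obstacle. Put
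$$A=\{x:K+x\subset\overline\Omega\},\qquad \Lambda(x)=\lambda_1\big(\Omega\setminus(K+x)\big),$$
where $\lambda_1$ is the first Dirichlet eigenvalue. Henrot ([11], [12, §3.5]) lists the following open problem: for a ball in a general domain, show that $\Lambda$ is smallest when the ball touches the boundary and largest at one particular position. Exner and Mantile [7] studied the corresponding question for a point interaction.

### Previous results

- For a ball in a ball, the concentric position is the maximizer and the touching positions are the minimizers (Hersch [13], Harrell–Kröger–Kurata [10], Kesavan [14]).
- For a ball in a convex domain *with a hyperplane of symmetry*, maximizers are centred on that hyperplane and minimizers touch the boundary [10]. Anoop and Ashok Kumar [1] extended the underlying monotonicity by polarization, again under reflection hypotheses.
- Without symmetry, there are asymptotic formulas for small obstacles [8], and bounds on the distance from a maximizing obstacle to the maximum points of the ground state of $\Omega$ [9].
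- For a point interaction in a convex domain, moving planes confine the optimal positions to a central subset [7], which in general is not a single point. A Faber–Krahn inequality is proved in [16].

To my knowledge, neither uniqueness of the maximizer nor boundary contact of the minimizers was known even for a disc in a general convex planar domain.

### New results

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be bounded, open and convex. Let $K$ be compact and convex with nonempty interior, and suppose that some translate of $K$ lies in $\Omega$. Then $\Lambda$ is continuous on the convex set $A$ and analytic in its interior $A^\circ$. Moreover:*

*(a) $\Lambda$ has exactly one local maximum point $x_*$ in $A$.*

*(b) $\Lambda$ has no critical point in $A^\circ\setminus\{x_*\}$. If $x_*\in A^\circ$, then $D^2\Lambda(x_*)$ is negative definite.*

*(c) Every local minimum point of $\Lambda$ is an extreme point of $A$. In particular, the obstacle then touches $\partial\Omega$.*

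If $\Omega$ is a polygon, so is $A$, and (c) says that a minimizing obstacle touches two nonparallel sides. If $\Omega$ and $K$ are invariant under the same nontrivial rotation, (a) says that the concentric position is the unique maximizer. This covers all centrally symmetric pairs.

We turn to point interactions. For $\xi<\lambda_1(\Omega)$, let $G_\xi$ be the Dirichlet Green function of $-\Delta-\xi$, and put
$$r_\Omega(x,\xi)=\lim_{y\to x}\Big(G_\xi(y,x)+\frac1{2\pi}\log|y-x|\Big).$$
The principal eigenvalue $\xi_\alpha(x)$ of the point interaction at $x$ with coupling $\alpha\in\mathbb R$ is the unique solution $\xi<\lambda_1(\Omega)$ of $r_\Omega(x,\xi)=\alpha$. See [7, §3], whose coupling constant is an affine function of ours.

**Theorem 2.** *Let $\Omega\subset\mathbb R^2$ be bounded, open and convex. For every $\xi<\lambda_1(\Omega)$, the function $r_\Omega(\cdot,\xi)$ has exactly one critical point, a nondegenerate global maximum. For every $\alpha\in\mathbb R$, the function $\xi_\alpha$ has exactly one critical point, a nondegenerate global minimum.*

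At $\xi=0$ the first assertion is the classical theorem on the Robin function [3]. For higher dimensions and powers of the Laplacian, see [4, 15]. Those results rest on convexity inequalities. The main new range here is $0<\xi<\lambda_1(\Omega)$.

Without convexity, Henrot's problem has a negative answer.

**Theorem 3.** *There is a smooth bounded connected domain $\Omega\subset\mathbb R^2$ in which no minimizing position of the unit disc touches $\partial\Omega$.*

The method is two-dimensional. I do not prove Theorems 1 or 2 in higher dimensions, nor that the superlevel sets of $\Lambda$ are convex. The domain in Theorem 3 is multiply connected.

### Idea of the proof

Hold $K$ fixed and move the outer domain. At a critical position, the pressure $|\nabla u|^2ds$ on $\partial K$ has zero resultant. Take two critical configurations with the same eigenvalue and normalize them to have equal total pressure. The difference of their pressures is orthogonal to $1$ and to both components of the normal, so it changes sign at least four times. But the two outer boundaries cross only twice, and a nodal argument then allows only two sign changes. To make the eigenvalues equal, we replace one outer domain by a parallel body.

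The orthogonality step comes from the classical proof of the four-vertex theorem. Nodal arguments based on two boundary sign changes are familiar from the study of critical points of solutions; see Cabré–Chanillo [2] and, recently, [6].

## 2. Pressure and the first-order condition

In Sections 2–4, $K$ is fixed and $0\in\operatorname{int}K$. We write $\mathbb S$ for the unit circle, $B$ for the unit disc, and $h_X$ for the support function of $X$. The outer normal $\nu$ of $K$ is defined at all but countably many points of $\partial K$; we call these points *smooth*. A *face* of $K$ is a set $\{z\in K:z\cdot\theta=h_K(\theta)\}$.

### 2.1 Containers

A *container* is a bounded open convex set $O$ such that $K\subset\overline O$ and some translate of $K$ lies in $O$. Put
$$D=O\setminus K,\qquad\lambda(O)=\lambda_1(D),\qquad N=\{\theta\in\mathbb S:h_O(\theta)=h_K(\theta)\}.$$
Objects attached to a container $O_i$ carry the index $i$.

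A point of $\partial K$ lies on $\partial O$ exactly when one of its outer normals belongs to $N$. If $K+p\subset O$, then $p\cdot\theta<0$ on $N$. Hence the shortest closed arc $Z\supset N$ has length less than $\pi$. We set $Z=\emptyset$ if $N=\emptyset$.

The set $D$ is the union of the open convex caps
$$C_\theta=\{y\in O:y\cdot\theta>h_K(\theta)\},$$
and $C_\theta\ne\emptyset$ exactly when $\theta\notin N$. A nonempty cap meets all caps with nearby directions. For $y\in D$, the set $I(y)=\{\theta:y\cdot\theta\ge h_K(\theta)\}$ is an arc disjoint from $N$. The components of $D$ are therefore the sets $\bigcup_{\theta\in J}C_\theta$, where $J$ is a component of $\mathbb S\setminus N$. We call the component with $J=\mathbb S\setminus Z$ the *main chamber*, and the others *pockets*.

A component contains every cap that it meets, so it determines $h_O$ on an open arc. This gives the following fact.

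**(C)** *If $D_0$ and $D_1$ have a common component, then $h_0=h_1$ on an open arc.*

A *ground state* of $O$ is a nonnegative first eigenfunction of $D$, extended by zero. It is continuous on $\mathbb R^2$, since $D$ has an exterior cone at every boundary point. Its positivity set is a union of components of $D$. Any nonzero nonnegative function in $H^1_0(D)$ with Rayleigh quotient at most $\lambda(O)$ is a ground state. "Normalized" means normalized in $L^2$.

Suppose containers $O_k$ converge to a container $O$ in the Hausdorff metric. Then $\lambda(O_k)\to\lambda(O)$, and normalized ground states converge in $L^2$ along a subsequence to a ground state of $O$. Indeed, every compact subset of $D$ eventually lies in $D_k$, which gives the upper bound. A weak $H^1$ limit of ground states vanishes a.e. outside $D$, so it lies in $H^1_0(O)\cap H_0^1(\mathbb R^2\setminus K)=H^1_0(D)$. This gives the lower bound.

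### 2.2 Pressure

To allow corners, we use a conformal map $\Phi:\{|\zeta|>1\}\to\mathbb C\setminus K$ fixing $\infty$. We need the following classical facts [17].

- $\Phi$ extends to a homeomorphism of the closures.
- Arc length on $\partial K$ is $|\Phi'(e^{i\vartheta})|d\vartheta$. Almost everywhere, $\Phi'\neq0$ and $\nu=\zeta\Phi'/|\zeta\Phi'|$.
- Since $K$ is convex, $\operatorname{Re}(1+\zeta\Phi''/\Phi')>0$. Equivalently, the curves $\Gamma_\rho=\Phi(\{|\zeta|=\rho\})$ are convex.

Herglotz's formula gives $\log(\Phi'(\zeta)/\Phi'(\infty))=2\int\log(1-\tau/\zeta)\,dP(\tau)$ for a probability measure $P$ on $\mathbb S$. Hence $\Phi'$ is bounded.

If $r_0B\subset K$, convexity of $\Gamma_\rho$ gives
$$\operatorname{Re}\frac{\Phi}{\zeta\Phi'}\ge\frac{r_0}{|\zeta\Phi'|}.$$
The left side has circular mean $1$. So $1/\Phi'$ belongs to the Hardy class $H^1$ and converges to its boundary values in $L^1$. Thus $d\omega=d\vartheta/|\Phi'|$ is a finite measure on $\partial K$, with the same null sets as arc length.

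Let $u$ be a ground state and $U=u\circ\Phi$. On $\Phi^{-1}(D)$ we have $-\Delta U=\lambda|\Phi'|^2U$, with bounded right side. So $U$ is $W^{2,p}$ for all $p<\infty$, and hence $C^1$, up to the unit circle near every point that $\Phi$ maps into $O$. For $z=\Phi(e^{i\vartheta})$ define
$$g(z)=\partial_\rho U(e^{i\vartheta})\ \text{ if }z\in O,\qquad g(z)=0\ \text{ if }z\in\partial O.$$
By Hopf's lemma, $g(z)>0$ exactly when $z\in O$ and $u>0$ in $D$ near $z$. The *pressure* and the *force* are
$$d\mu=g^2d\omega=|\nabla u|^2ds,\qquad F(u)=\int_{\partial K}\nu\,d\mu .$$

**Lemma 4.** *(i) If $K\subset O$ and $u$ is the normalized ground state, then $x\mapsto\lambda(O-x)$ is analytic near $0$, with gradient $F(u)$ at $0$.*

*(ii) If $O_k\to O$ and normalized ground states $u_k$ converge to $u$ in $L^2$, then $F(u_k)\to F(u)$.*

*Proof.* (i) Here $D$ is connected, so the eigenvalue is simple. Take $\chi\in C_c^\infty(O)$ equal to $1$ near $K$, and pull back $O\setminus(K+x)$ by $y\mapsto y+\chi(y)x$. Analytic perturbation theory gives analyticity and the gradient $-\int T\nabla\chi$, where
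$$T=2\nabla u\otimes\nabla u-(|\nabla u|^2-\lambda u^2)\,\mathrm{Id}.$$
Since $\operatorname{div}T=0$ in $D$, the gradient equals $\int_{\Gamma_\rho}T\nu\,ds$ for $\rho$ near $1$. In complex notation this is
$$\int_0^{2\pi}\Big[(U_\rho+iU_\vartheta/\rho)^2+\lambda|\Phi'|^2U^2\Big]\frac{\zeta}{\overline{\Phi'}}\,d\vartheta .$$
As $\rho\downarrow1$, the bracket tends uniformly to $g^2$ and the last factor converges in $L^1$. The limit is $F(u)$.

(ii) The $u_k$ are uniformly bounded, by the heat kernel bound, and satisfy $-\Delta u_k\le\lambda(O_k)u_k\le C$ in $\mathbb R^2$. A radial barrier for $U_k$ gives $g_k\le C$. A quadratic barrier in a strip containing $O_k$ gives
$$u_k(y)\le C\,(h_k(\theta)-y\cdot\theta)_+\qquad(\theta\in\mathbb S).\tag{1}$$
If $z\in\partial K\cap O$, elliptic estimates give $g_k(z)\to g(z)$.

Now let $z=\Phi(\zeta_0)\in\partial O$ be a smooth point of $\partial K$, and put $\theta=\nu(z)$. Then $h_k(\theta)\to z\cdot\theta$, and $(z-y)\cdot\theta\le o(|y-z|)$ for $y\notin K$. Put $M_k(r)=\sup_{|\zeta-\zeta_0|\le r}U_k$. Since $\Phi$ is Lipschitz, (1) yields $\limsup_kM_k(r)=o(r)$. A barrier at scale $r$ gives $g_k(z)\le C(M_k(r)/r+r)$. Hence $g_k(z)\to0=g(z)$. Dominated convergence completes the proof. ∎

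### 2.3 Balanced ground states

Call a ground state *balanced* if
$$F(u)=\int\theta\,d\sigma(\theta)$$
for some finitely supported measure $\sigma\ge0$ on $N$. The measure $\sigma$ represents the reaction of the wall.

**Lemma 5.** *Let $L(x)=\lambda(O-x)$ on $A_O=\{x:K+x\subset\overline O\}$. If $0$ is a local maximum point or an interior critical point of $L$, then $O$ has a balanced ground state.*

*Proof.* The interior case follows from Lemma 4(i). In the other case, $L(x)-|x|^2$ has a strict maximum at $0$ on $A_O\cap r\overline B$ for some $r>0$. Fix $p\in A_O^\circ$ and put
$$A_k=(1-1/k)A_O+p/k\subset A_O^\circ .$$
Maximizers $x_k$ of $L(x)-|x|^2$ on $A_k\cap r\overline B$ tend to $0$. For large $k$ they satisfy
$$(\nabla L(x_k)-2x_k)\cdot(x-x_k)\le0\qquad(x\in A_k).$$
By Lemma 4, some ground state $u$ of $O$ satisfies $F(u)\cdot x\le0$ for all $x\in A_O$.

We have $A_O=\{x:x\cdot\theta\le h_O(\theta)-h_K(\theta)\text{ for all }\theta\}$. So if $e\cdot\theta<0$ on $N$, a small positive multiple of $e$ lies in $A_O$, and $F(u)\cdot e\le0$. By duality, $F(u)$ lies in the convex cone generated by $N$. That cone is generated by the endpoints of $Z$. ∎

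**Lemma 6.** *Let $u$ be balanced and vanish in all pockets. Put $m=\nu_\#\mu-\sigma$, a signed measure on $\mathbb S$. Then*
$$\int\theta\,dm=0,\qquad m(\mathbb S)>0,$$
*and the open set $\Gamma=\{g>0\}\subset\partial K$ is not contained in the union of two faces.*

*Proof.* The first identity is the definition of balance. If $N=\emptyset$, then $\sigma=0$ and $\Gamma=\partial K$, and the rest is clear.

Otherwise put $J=\mathbb S\setminus Z$. Then $\Gamma$ consists of the points of $\partial K$ all of whose outer normals lie in $J$. It is connected, by monotonicity of the Gauss map. It is nonempty, since a segment from the main chamber to $0$ first meets $K$ at a point of $\Gamma$.

Let $Z$ have midpoint $\theta_Z$ and length $2\gamma<\pi$. The function $\phi(\theta)=\cos\gamma-\theta\cdot\theta_Z$ is positive on $J$ and nonpositive on $Z$. Therefore
$$m(\mathbb S)\cos\gamma=\int\phi\,dm>0 .$$

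If $\Gamma$ lay in two faces, it would be a segment, or two segments with a common vertex in $\Gamma$. Then $F(u)$ would be a positive multiple of an outer normal at a point of $\Gamma$, so its direction would lie in $J$. This is impossible, because $F(u)$ lies in the cone over $Z$. ∎

**Lemma 7.** *Let $O\ne O'$ be containers with $\lambda(O)\le\lambda(O')$ and*
$$h_O(\theta)-h_{O'}(\theta)=t+e\cdot\theta,\qquad t\ge0,\ e\in\mathbb R^2.$$
*Then every ground state of $O$ vanishes in all pockets of $O$.*

*Proof.* On $N$ we have $h_O=h_K\le h_{O'}$. The function $v\mapsto t|v|+e\cdot v$ is sublinear, so $h_O\le h_{O'}$ on all of $Z$.

Let $y$ lie in a pocket $P$, so that $I(y)\subset Z$. For $\theta\in Z$ we have $y\cdot\theta<h_O(\theta)\le h_{O'}(\theta)$. For $\theta\notin Z$ we have $y\cdot\theta<h_K(\theta)\le h_{O'}(\theta)$. Thus $P\subset O'\setminus K$.

If a ground state $u$ of $O$ were positive on $P$, then $u\mathbf 1_P$ would be a ground state of $O'$. So $P$ would be a common component, contradicting (C). ∎

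## 3. Comparing two containers with the same eigenvalue

Throughout this section we assume
$$\lambda(O_0)=\lambda(O_1)=\lambda,\qquad\eta:=h_1-h_0\text{ has at most two zeros on }\mathbb S.\tag{H}$$
Let $u_0,u_1$ be ground states with arbitrary normalization.

By (C), $D_0$ and $D_1$ have no common component. In particular the containers are not nested, since a ground state of the smaller one would be a ground state of the larger one. So $\{\eta>0\}$ and $\{\eta<0\}$ are nonempty open arcs with the same two endpoints.

Put $d_i=\operatorname{dist}(\cdot,O_i)$, and on $E=\mathbb R^2\setminus K$ define
$$V=u_1-u_0+d_0-d_1 .$$
Let $\widehat E$ be $E$ together with the circle of directions at infinity. Since $d_i(\rho\theta)=\rho-h_i(\theta)+O(1/\rho)$ uniformly in $\theta$, the function $V$ extends continuously to $\widehat E$, with $V=\eta$ at infinity.

**Lemma 8.** *The sets $\{V>0\}$ and $\{V<0\}$ are path-connected in $\widehat E$.*

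*Proof.* By symmetry it suffices to treat $\{V>0\}$. Suppose first that $d_0(y)>d_1(y)$. Write $y=p+s\theta$, where $p$ is the nearest point of $\overline{O_0}$ and $s=d_0(y)$. As $s$ increases, $u_0=0$ and $d_0=s$, while $d_1$ is $1$-Lipschitz. Hence $d_0-d_1$ does not decrease. The ray therefore joins $y$, within $\{V>0\}$, to the arc $\{\eta>0\}$ at infinity.

It remains to show that every component $W$ of $\{V>0\}\cap E$ contains such a point. Suppose instead that $d_0\le d_1$ on $W$. Then $u_1>u_0\ge0$ on $W$, so $d_1=d_0=0$ there. Since $W$ is open, $W\subset D_0\cap D_1$.

Thus $V=u_1-u_0$ is a positive solution of $-\Delta V=\lambda V$ in $W$. It has finite energy and vanishes continuously on $\partial W$. So $V\mathbf 1_W\in H_0^1(W)$ has Rayleigh quotient $\lambda$ and is a ground state of both containers. Then $W$ is a common component, a contradiction. ∎

**Lemma 9.** *There is no nonempty open arc of $\partial K$ on which $g_0>0$ and $g_1=g_0$ almost everywhere.*

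*Proof.* Such an arc contains a point of $O_0\cap O_1$, near which $g_1=g_0$ by continuity. Near the corresponding point of the unit circle, $Y=U_1-U_0$ has zero Cauchy data. Its extension by zero is a $W^{2,2}$ solution of $|\Delta Y|\le C|Y|$, so it vanishes by unique continuation.

By analyticity, $u_0=u_1>0$ on a component $W$ of $D_0\cap D_1$. At each point of $\partial W$ one of the two functions vanishes, and hence both do. So $W$ is a common component of $D_0$ and $D_1$, a contradiction. ∎

A *mark* is a pair $(z,\theta)$, where $z\in\partial K$ and $\theta$ is an outer unit normal at $z$. Its *ray* is $\{z+s\theta:s>0\}$. For every $\varepsilon>0$, the map $(z,\theta)\mapsto z+\varepsilon\theta$ identifies the marks with the Jordan curve $\partial(K+\varepsilon B)$. The map $(z,\theta)\mapsto\theta$ is monotone of degree one.

Call a mark *positive* or *negative* if $V$ has that sign on an initial segment of its ray. The following statements hold, as do their counterparts with indices and signs exchanged.

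**(S1)** *If $z$ is smooth and $g_1(z)>g_0(z)$, then $(z,\nu(z))$ is positive.* Indeed, $z\in O_1$. If also $z\in O_0$, the $C^1$ function $U_1-U_0$ vanishes on the circle and has positive radial derivative there. If $z\in\partial O_0$, then $u_0=d_1=0$ and $d_0=s$ on an initial segment of the ray.

**(S2)** *If $\theta\in N_0\setminus N_1$, then every mark $(z,\theta)$ is positive.* On its ray, $u_0=0$ and $d_0=s$. Also $d_1<s$, since $z\in\overline{O_1}$ and $\theta$ is not an outer normal of $\overline{O_1}$ at $z$.

**(S3)** *If $\theta\in N_0\cap N_1$, then $V=0$ on the ray of $(z,\theta)$, including its end at infinity.* On this ray $u_0=u_1=0$ and $d_0=d_1=s$.

We will use paths in $\widehat E$ that leave or approach $K$ along rays of marks. Cutting them at $\partial(K+\varepsilon B)$ for small $\varepsilon$ gives paths in a closed annulus. The Jordan curve theorem then gives two facts.

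**(T1)** Two disjoint paths cannot join interlaced pairs of marks.

**(T2)** Three disjoint paths from marks to the circle at infinity preserve cyclic order.

**Proposition 10.** *Assume (H), and let $\sigma_i\ge0$ be finitely supported measures on $N_i$. There is a function $\phi(\theta)=a+b\cdot\theta$, not identically zero, such that*
$$\phi(\nu)\,(g_1-g_0)\ge0\ \text{ a.e. on }\partial K,\qquad\phi\,(\sigma_0-\sigma_1)\ge0\ \text{ on }\mathbb S .$$

*Proof.* For each $\theta\in N_0\cap N_1$ at which $\sigma_0-\sigma_1$ has a nonzero atom, choose one mark $(z,\theta)$ and assign it the sign of that atom. Adjoin its ray, including the end at infinity, to $\{V>0\}$ or $\{V<0\}$ accordingly.

By (S3), the enlarged sets are disjoint. They remain path-connected, because such a $\theta$ is a zero of $\eta$ and hence an endpoint of both arcs at infinity. By (T1), no two positive marks interlace two negative marks.

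If marks of one sign are absent, take $\phi=\pm1$. Otherwise, the circle of marks is the union of two closed arcs with disjoint interiors, one containing the positive marks and the other the negative marks. The normal angles of these arcs fill intervals $[\vartheta_1,\vartheta_2]$ and $[\vartheta_2,\vartheta_1+2\pi]$, respectively. Take
$$\phi(e^{i\vartheta})=\cos\Big(\vartheta-\frac{\vartheta_1+\vartheta_2}2\Big)-\cos\frac{\vartheta_2-\vartheta_1}2 .$$
This is nonnegative on the first interval and nonpositive on the second. Both inequalities now follow from (S1), (S2) and the assigned signs. ∎

**Corollary 11.** *Under (H), the two containers cannot both have a balanced ground state that vanishes in all pockets.*

*Proof.* Suppose they do, and let $m_0,m_1$ be the measures of Lemma 6. Multiplying $u_i$ by $c$ and $\sigma_i$ by $c^2$ multiplies $m_i$ by $c^2$. So we may assume $m_0(\mathbb S)=m_1(\mathbb S)$. With $\phi$ from Proposition 10,
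$$0=\int\phi\,d(m_1-m_0)=\int\phi(\nu)(g_1^2-g_0^2)\,d\omega+\int\phi\,d(\sigma_0-\sigma_1).$$
The first integrand and the last integral are nonnegative. Since $\phi$ has at most two zeros, $g_0=g_1$ almost everywhere outside at most two faces. By Lemma 6, some open arc outside these faces has $g_0>0$. This contradicts Lemma 9. ∎

## 4. Proof of Theorem 1

We have $\Lambda(x)=\lambda(\Omega-x)$. Continuity and analyticity were proved in Section 2.

### 4.1 Uniqueness

Let $x_0$ be a local maximum point in $A$ or a critical point in $A^\circ$. Put $O_0=\Omega-x_0$ and $\lambda=\Lambda(x_0)$. We claim that
$$\Lambda(x)<\lambda\qquad\text{for all }x\in A\setminus\{x_0\}.\tag{2}$$

Suppose that $\Lambda(x')\ge\lambda$ for some $x'\ne x_0$. By Lemma 5, $O_0$ has a balanced ground state. By Lemma 7 with $O'=\Omega-x'$, that ground state vanishes in all pockets.

For $t\ge0$ define
$$M(t)=\max\{\lambda(\Omega+tB-x):K+x\subset\overline{\Omega+tB}\}.$$
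The admissible pairs $(t,x)$ form a closed convex set, whose sections are nonempty and locally uniformly bounded. These sections depend continuously on $t$, so $M$ is continuous. Also $M(t)\to0$ as $t\to\infty$, because the domains contain discs of radius $(2t-\operatorname{diam}K)/4$.

If $M(0)=\lambda$, take $t=0$ and $x_1=x'$. If $M(0)>\lambda$, choose $t>0$ with $M(t)=\lambda$, and let $x_1$ be a corresponding maximizer. In both cases $O_1=\Omega+tB-x_1$ has eigenvalue $\lambda$, and
$$h_1-h_0=t+(x_0-x_1)\cdot\theta\not\equiv0 .$$
Thus (H) holds. By Lemma 5, $O_1$ has a balanced ground state, and by Lemma 7 it vanishes in all pockets. This contradicts Corollary 11.

This proves (2). Since $A$ is compact, (a) and the first assertion of (b) follow.

### 4.2 Nondegeneracy

Suppose that $x_*\in A^\circ$ and $D^2\Lambda(x_*)e=0$ for some $e\ne0$. Put $O=\Omega-x_*$, with normalized ground state $u$.

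Choose a smooth $\chi$ equal to $0$ near $K$ and to $1$ near $\partial O$. Pull back $(RO-x)\setminus K$ by
$$y\mapsto y+\chi(y)\big((R-1)y-x\big).$$
The eigenvalue, and the pulled-back normalized ground state in $H^1_0(D)$, are analytic in $(R,x)$ near $(1,0)$.

For $R\ge1$ we have $RO\setminus K\supset RD$, so $\partial_R\lambda\le-2\lambda<0$ at $(1,0)$. The implicit function theorem gives $R(s)=1+O(s^2)$ such that $O_s=R(s)O-se$ has the same eigenvalue as $O$.

For small $s>0$, the pair $O,O_s$ satisfies (H). Indeed, either $R(s)=1$, or the zeros of $h_{O_s}-h_O$ correspond to the two support lines of $O$ through the exterior point $se/(R(s)-1)$.

Let $u_s$ be the normalized ground state of $O_s$, and put $w=\partial_su_s|_{s=0}$ in $D$. Then
$$-\Delta w=\lambda w,\qquad w-\chi\,\partial_eu\in H^1_0(D).\tag{3}$$
Near $K$, the quotients $(u_s-u)/s$ solve the same equation, vanish on $\partial K$, and converge to $w$ in $H^1$. Elliptic estimates in the conformal coordinate give
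$$g_s=g\,(1+sf+o(s))\ \text{ uniformly},\qquad f=\partial_\rho(w\circ\Phi)/g\in C(\partial K).$$
By Lemma 4, $F(u_s)=sD^2\Lambda(x_*)e+O(s^2)=O(s^2)$. Hence $\int f\nu\,d\mu=0$. Let $c$ be the $\mu$-average of $f$. Since also $\int\nu\,d\mu=0$, the function $f-c$ is orthogonal to $1,\nu_1,\nu_2$ in $L^2(\mu)$.

Apply Proposition 10 to the ground states $(1+cs)u$ and $u_s$. Normalize the coefficients of the resulting functions $\phi_s$ to unit length, and let $s\downarrow0$ along a subsequence. We obtain $\phi=a+b\cdot\theta\not\equiv0$ with $\phi(\nu)(f-c)\ge0$ almost everywhere. This function has $\mu$-integral zero, so $f=c$ on an open arc. Unique continuation, as in Lemma 9, gives $w=cu$ in $D$.

By (3), $\chi\,\partial_eu\in H_0^1(D)$. So on almost every chord of $O$ parallel to $e$, $\partial_eu$ tends to zero at the endpoints. But a convex curve is twice differentiable almost everywhere. Hence almost every such chord ends transversally at a point where $O$ has an interior tangent disc. This contradicts Hopf's lemma.

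The Hessian at $x_*$ is therefore nonsingular. Since $x_*$ is a maximum, it is negative definite. This proves (b).

### 4.3 Minima

By (2), there is no interior local minimum. Suppose that a local minimum lies in an open segment $S\subset\partial A$, with unit direction $e$ and outer normal $n$.

For $x\in S$, the set $N$ of the container $\Omega-x$ is nonempty and consists of outer normals of $A$ at $x$. So $N=\{n\}$. Hence $D$ is connected and the normalized ground state $u_x$ is unique. By Lemma 4, $F(u_x)$ is continuous on $A^\circ\cup S$. It follows that $\Lambda$ is $C^1$ along $S$, with derivative $F(u_x)\cdot e$.

There are points $x_0$ and $x_1=x_0+\tau e$ in $S$, with $\tau>0$, such that
$$\Lambda(x_0)=\Lambda(x_1),\qquad F(u_{x_0})\cdot e\le0\le F(u_{x_1})\cdot e.\tag{4}$$
Indeed, if the minimum is not strict along $S$, take two nearby minimum points. If it is strict, fix a slightly higher level and take the nearest point on each side at which that level is attained.

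The containers $O_i=\Omega-x_i$ satisfy (H), with $\eta=-\tau e\cdot\theta$. Removing the faces with normals $\pm n$ from $\partial K$ leaves two open arcs $\Gamma_\pm$, on which $\pm\nu\cdot e>0$. Both $g_0$ and $g_1$ are positive on these arcs.

Rescale the ground state of $O_1$ so that
$$\int_{\Gamma_+}(g_1^2-g_0^2)\,|\nu\cdot e|\,d\omega=0 .$$
Rescaling preserves the signs in (4), so
$$\int_{\Gamma_-}(g_1^2-g_0^2)\,|\nu\cdot e|\,d\omega\le0 .$$
By Lemma 9, there are smooth points $z_\pm\in\Gamma_\pm$ with $g_1(z_+)>g_0(z_+)$ and $g_1(z_-)<g_0(z_-)$. Lemma 8, (S1) and (S3) now give three disjoint paths:

- a ray in $\{V=0\}$, from a mark with normal $n$ to the direction $n$ at infinity;
- a path in $\{V>0\}$, from the mark at $z_+$ to the direction $-e$;
- a path in $\{V<0\}$, from the mark at $z_-$ to the direction $e$.

Their starting marks have the cyclic order of $(n,e,-e)$, whereas their ends have the cyclic order $(n,-e,e)$. This contradicts (T2) and proves (c). ∎

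## 5. Proof of Theorem 2

**Preliminaries.** The function $r=r_\Omega$ is smooth. The resolvent identity and scaling give
$$\partial_\xi r=\|G_\xi(\cdot,x)\|_2^2>0,\qquad r_{R\Omega}(Rx,\xi)=r_\Omega(x,R^2\xi)+\frac{\log R}{2\pi}.\tag{5}$$
The norm in (5) is bounded uniformly in $x$, locally uniformly in $\xi<\lambda_1(\Omega)$. Also, $2\pi r(x,0)$ is the logarithm of the conformal radius. Hence $r(x,\xi)\to-\infty$ and $\xi_\alpha(x)\to\lambda_1(\Omega)$ as $x\to\partial\Omega$. So $r(\cdot,\xi)$ attains its maximum and $\xi_\alpha$ attains its minimum.

Fix $\xi$. Let $O_0\neq O_1$ be positively homothetic copies of $\Omega$, both containing $0$, with $\xi<\lambda_1(O_i)$. Let $G_i$ be their Green functions with pole $0$, extended by zero, and put
$$V=G_1-G_0+d_0-d_1 .$$
The singularities cancel, so $-\Delta V=\xi V$ in $O_0\cap O_1$.

The function $h_1-h_0$ is linear or is, up to sign, the support function of a convex body. In either case its positivity set and its negativity set are connected, possibly empty. The proof of Lemma 8 applies, because a nodal domain inside $O_0\cap O_1$ is excluded by $\xi<\lambda_1(O_0)$. Therefore:

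**(P)** *$\{V>0\}$ and $\{V<0\}$ are path-connected in the plane compactified by its circle of directions.*

Write the Green function of $O_i$ as a fixed real radial fundamental solution plus a smooth symmetric function $H_i(y,x)$. Symmetry gives
$$V(0)=r_{O_1}(0,\xi)-r_{O_0}(0,\xi),\qquad2\nabla V(0)=\nabla r_{O_1}(0,\xi)-\nabla r_{O_0}(0,\xi).\tag{6}$$

**Uniqueness.** Let $x_0$ be a critical point of $r(\cdot,\xi)$ with value $a$, and put $O_0=\Omega-x_0$. Suppose that $r(x',\xi)\ge a$ for some $x'\ne x_0$.

By (5), $\max r_{R\Omega}(\cdot,\xi)$ is continuous for $0<R\le1$ and tends to $-\infty$ as $R\to0$. So there is a homothetic copy $O_1\ne O_0$, of ratio $R\le1$, for which $r_{O_1}(\cdot,\xi)$ has its maximum at $0$, with value $a$. If $a$ is already the maximum for $\Omega$, we take $O_1=\Omega-x'$.

By (6), $V(0)=0$ and $\nabla V(0)=0$. The function $V$ does not vanish identically near $0$. Otherwise $G_0=G_1$ on $O_0\cap O_1$, and positivity would force $O_0=O_1$. Its leading Taylor term is thus a harmonic polynomial of degree at least two. So $V$ has alternating signs on four short segments issuing from $0$. This contradicts (P) and the Jordan curve theorem.

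Hence every critical point of $r(\cdot,\xi)$ is its strict global maximum.

**Nondegeneracy.** Put the critical point at $0$, and suppose $D_x^2r(0,\xi)e=0$ with $e\neq0$. Let $V_{R,s}$ be the function above for $O_0=\Omega$ and $O_1=R\Omega-se$. In $\Omega$, define $w=\partial_sV_{R,s}$ and $\widetilde w=\partial_RV_{R,s}$ at $(R,s)=(1,0)$. Then $-\Delta w=\xi w$, and (5) and (6) give
$$w(0)=0,\qquad\nabla w(0)=0,\qquad\widetilde w(0)=\frac1{2\pi}+2\xi\|G_\xi(\cdot,0)\|_2^2>0 .$$
For $\xi<0$, the last inequality follows by comparison with the free Green function, whose squared norm is $1/(4\pi|\xi|)$.

We have $w(y)=e\cdot(\nabla_y+\nabla_x)G_\xi(y,x)|_{x=0}$, and $\nabla_xG_\xi(y,0)$ vanishes continuously on $\partial\Omega$. If $w\equiv0$, then so does $e\cdot\nabla_yG_\xi(y,0)$, which contradicts Hopf's lemma as in §4.2. Thus $w\not\equiv0$. Choose four short segments $(0,y_j]$, in cyclic order, on which $w$ has the signs $+,-,+,-$ and on whose closures $\widetilde w>0$.

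Fix $\kappa>0$ with $\kappa\widetilde w(y_j)<|w(y_j)|$ for all $j$. Put $V^\pm=V_{1\pm\kappa s,s}$. Domain monotonicity gives $V^-\le V^+$, and $V^\pm/s\to w\pm\kappa\widetilde w$ uniformly near $0$.

For small $s>0$, (P) gives a path from $y_1$ to $y_3$ in $\{V^->0\}$ and a path from $y_2$ to $y_4$ in $\{V^+<0\}$. These paths are disjoint. The first avoids $[0,y_2]\cup[0,y_4]$, where $V^-<0$. The second avoids $[0,y_1]\cup[0,y_3]$, where $V^+>0$. Adding the segments gives two loops that cross at $0$ and are otherwise disjoint. This is impossible, so $D^2_xr(0,\xi)$ is negative definite.

**The eigenvalue.** Let $x_0$ be a critical point of $\xi_\alpha$, and put $\xi=\xi_\alpha(x_0)$. Then $x_0$ is critical for $r(\cdot,\xi)$. For $x\ne x_0$ we therefore have $r(x,\xi)<\alpha$, and so $\xi_\alpha(x)>\xi$. Finally, $D^2\xi_\alpha(x_0)=-D_x^2r/\partial_\xi r$ is positive definite. ∎

## 6. Proof of Theorem 3

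We first treat a penetrable circular wall, and then replace the wall by small holes.

Let $K=\overline B$ and write $B_r=rB$. Fix $R>4$ so large that the annulus $Q=\{2<|y|<R\}$ satisfies $\lambda_1(Q)<\lambda_1(B_2)$. On $H_0^1(B_R)$ consider the form
$$q_\beta(v)=\int|\nabla v|^2+\beta\int_{|y|=2}v^2\,ds .$$
Let $\ell_\beta$ be its lowest eigenvalue, and let $\ell_\beta(x)$ be its lowest eigenvalue on functions vanishing on $K+x$. Put
$$X=\{|x|=1\}\cup\{3\le|x|\le R-1\}.$$

**Step 1: for large $\beta$, $\ell_\beta(0)<\ell_\beta(x)$ for every $x\in X$.**

Otherwise there are $\beta\to\infty$ and points $x_\beta\to x$ in $X$ with
$$\ell_\beta(x_\beta)\le\ell_\beta(0)\le\lambda_1(Q).$$
Any weak $H^1$ limit of the corresponding normalized ground states $u_\beta$ vanishes on $|y|=2$ and has energy at most $\lambda_1(Q)$. It is therefore the ground state $\psi_Q$ of $Q$. It also vanishes on $K+x$, so $|x|=1$. After rotations we may assume $x_\beta=x$.

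Let $\psi=\psi_\beta$ be the normalized ground state of $q_\beta$ without the obstacle. It is radial and also converges to $\psi_Q$. Let $\varepsilon$ be its value on $|y|=2$, so that $\varepsilon\to0$.

In $B_2$ we have $\psi=\varepsilon J_0(\sqrt{\ell_\beta}\,|y|)/J_0(2\sqrt{\ell_\beta})$. In $Q$, $\psi$ is concave as a function of $\log|y|$. Hence, with constants independent of $\beta$,
$$\varepsilon\le\psi\le C\varepsilon\ \text{ in }B_2,\qquad\psi\ge c\,(\varepsilon+|y|-2)\ \text{ for }2\le|y|\le4 .$$

We use the ground state identity
$$q_\beta(\psi v)-\ell_\beta\int\psi^2v^2=\int\psi^2|\nabla v|^2 .$$
Taking $v=\min\{1,(|y|-1)_+\}$ gives $\ell_\beta(0)-\ell_\beta\le C\varepsilon^2$. Consequently $v_\beta=u_\beta/\psi$ satisfies
$$\int\psi^2|\nabla v_\beta|^2\le C\varepsilon^2 .$$
By interior estimates, $v_\beta\to1$ on $|y|=4$. Cauchy–Schwarz along radii gives
$$\int_0^{2\pi}|v_\beta(2,\vartheta)-v_\beta(4,\vartheta)|^2d\vartheta\le C\varepsilon^2\int_2^4\psi^{-2}dr\le C\varepsilon .$$
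So $v_\beta$ is bounded in $H^1(B_2)$. A weak limit has trace $1$ on $\partial B_2$ and vanishes on the tangent disc $K+x$.

At angle $\vartheta$ from the point of tangency, the radial gap between the two circles is $O(\vartheta^2)$. The limit therefore has energy at least $c\int_0^\delta\vartheta^{-2}d\vartheta=\infty$. This contradiction proves Step 1.

**Step 2: replacing the wall by holes.**

Fix such a $\beta$. Let $\Omega_k$ be $B_R$ minus $k$ closed discs of radius $r_k=e^{-k/(2\beta)}$, with equally spaced centres $p_j$ on $|y|=2$. We use the argument of Cioranescu and Murat [5].

Let $w_k$ be $0$ on the holes, $1$ outside the discs $B(p_j,1/k)$, and harmonic in between. Each of these annuli has capacity
$$c_k=\frac{2\pi}{\log(1/(kr_k))}\sim\frac{4\pi\beta}k .$$
Thus $w_k\rightharpoonup1$ in $H^1$, and $\int|\nabla(w_k\varphi)|^2\to q_\beta(\varphi)$ for Lipschitz $\varphi\in H_0^1(B_R)$. Taking for $\varphi$ the radial ground state of $\ell_\beta(0)$ gives
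$$\limsup_k\lambda_1(\Omega_k\setminus K)\le\ell_\beta(0).\tag{7}$$

Now let $v_k\in H_0^1(\Omega_k)$ converge weakly to $v$, and let $\varphi\in C_c^\infty(B_R)$. Integration by parts gives
$$\int\nabla w_k\cdot\nabla(\varphi v_k)=c_k\sum_j\operatorname*{mean}_{\partial B(p_j,1/k)}(\varphi v_k)\longrightarrow\beta\int_{|y|=2}\varphi v\,ds .$$
For the limit, replace each mean by the mean over the arc of $|y|=2$ of length $4\pi/k$ centred at $p_j$. By the scaled trace and Poincaré inequalities, the total error is $O(k^{-1/2})$. Expanding $\int|\nabla(v_k-w_k\varphi)|^2\ge0$, and then letting $\varphi\to v$, yields
$$\liminf_k\int|\nabla v_k|^2\ge q_\beta(v).\tag{8}$$

Suppose that for infinitely many $k$, a minimizing disc $K+x_k\subset\overline{\Omega_k}$ touches $\partial\Omega_k$. Pass to a subsequence with $x_k\to x$. The holes become dense on $|y|=2$, so the interior of $K+x$ misses that circle. Boundary contact excludes $|x|<1$. Hence $x\in X$. By (8), Step 1 and (7),
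$$\liminf_k\lambda_1\big(\Omega_k\setminus(K+x_k)\big)\ge\ell_\beta(x)>\ell_\beta(0)\ge\limsup_k\lambda_1(\Omega_k\setminus K).$$
This contradicts minimality. So $\Omega_k$ has the required property for all large $k$. ∎
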